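\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\lra}{\longrightarrow}

\title{\Large\bf THE ISOTROPY OF QUADRATIC SPACES\\ OVER REGULAR LOCAL RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\small{\bf Abstract:}
We prove Colliot-Th\'el\`ene's conjecture of 1979: a quadratic space over a
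regular local ring containing $1/2$ is isotropic if it is isotropic over the
field of fractions. The new case is that of ramified rings of mixed
characteristic, in every dimension. The proof rests on a moving lemma in which
a local complete intersection is completed to a global one by a one-surjective
pullback. The lemma shows that, away from the residue characteristic, the index
of the generic fibre of a smooth projective scheme over a regular local ring is
computed by finite \'etale multisections. As a second application, we establish
the Grothendieck--Serre conjecture over ramified regular local rings for
quasi-split groups without factors of type $E_8$, and for simply connected and
adjoint classical groups, outside an explicit set of residue characteristics
depending only on the root system.}

{\footnotesize\tableofcontents}

\section{Introduction and preliminaries}

A standard way to study a subvariety is to attach a second piece to it so that
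the union becomes a complete intersection. Since the union is easy to move, a
question about the first piece turns into a question about the second. On the
level of functions, the union is a pullback of two surjections. Hajac and Wagner
\cite{HW} showed, for principal coactions, that it pays to require only one of
the two maps to be surjective: the resulting decompositions are more plentiful,
and still allow a Mayer--Vietoris computation of an index. A similar pullback
appears below in computing the index of a smooth projective scheme.

Our aim is to settle the following conjecture of Colliot-Th\'el\`ene \cite{CT}.
Let $R$ be a regular local ring in which $2$ is invertible, and let $K$ be its
field of fractions. Then every quadratic space over $R$ that is isotropic over
$K$ has a unimodular isotropic vector over $R$. Panin \cite{Pa09} proved this
for rings containing $\mathbb Q$, using algebraic cobordism. Panin and Pimenov
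\cite{PP} extended it to rings containing a field, with finite residue fields
handled in \cite{Sc}. Recently, Panin and Gaidai-Turlov \cite{PG} proved it in
mixed characteristic $(0,p)$ for \emph{unramified} rings, that is, when $R/pR$
is regular. These proofs use the smoothness of $R$ over a field or a discrete
valuation ring. Such smoothness is not available for a ramified ring like the
localization of $\Z[x_1,\dots,x_d]/(p-x_1^2-\dots-x_d^2)$, $d\geq2$, at
$(x_1,\dots,x_d)$. We prove the conjecture for all $R$ (Theorem~\ref{ct}).

The geometric result behind it is Theorem~\ref{index}. It implies that if $X$ is
smooth and projective over a regular local ring $R$, if $X(K)\neq\emptyset$, and
if $\ell$ is a prime invertible in $R$, then $X$ has a point over a finite
\'etale $R$-algebra of rank prime to $\ell$. The passage from such a statement
to isotropy, via Springer's theorem, is Panin's strategy \cite{Pa09}, and
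Gabber's alterations were brought into this problem in \cite{PP}. What is new is
the way of moving cycles. We never move anything in the base. Instead, we glue
to a local complete intersection $Z$ another one, $Z'$, whose closed fibre has
smaller dimension, and we iterate.

It is here that one-surjective pullbacks matter. In classical liaison, as in
Hironaka's smoothing of cycles \cite{Hi}, both pieces are subschemes of the
union, and the second piece is in general not a local complete intersection. We
allow the gluing to contract part of $Z'$, and this keeps $Z'$ a local complete
intersection. The scheme $Z'$ is found on a blow-up. Blow-ups were used for a
related purpose by Koll\'ar and Voisin \cite{KV} in smoothing cycles over a
field. For earlier moving lemmas concerning the index, see \cite{GLL}.

Our second application concerns the Grothendieck--Serre conjecture, which
predicts that a generically trivial torsor under a reductive group over a
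regular local ring is trivial. It is known for rings containing a field
\cite{FP,Pa20}. For unramified rings, it was proved by \v{C}esnavi\v{c}ius
\cite{Ce1} for quasi-split groups, and in a recent preprint of Liu \cite{Liu} for
all groups. For ramified rings, it is known for special groups such as tori
\cite{CTS}, and there are results in low dimensions, for instance
\cite{BW,BFP,Guo}. We prove it in every dimension for orthogonal groups when
$1/2\in R$ (Corollary~\ref{witt}). Outside a short list of residue
characteristics, we also prove it for quasi-split groups without factors of type
$E_8$ (Theorem~\ref{qs}) and for a large class of semisimple groups of classical
type (Theorem~\ref{classical}). Only the last of these results depends on
\cite{Liu}.

The rest of this section collects the results that we quote. Section~2 contains
the gluing construction and the theorem on \'etale multisections. Section~3
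treats quadratic spaces, and Section~4 treats torsors under reductive groups.

All rings are commutative and unital. If $T$ is a scheme over a semilocal domain
$R$ with field of fractions $K$, then $T_K$ is its generic fibre, and $T_0$ is
the disjoint union of its fibres over the closed points. We often use the fact
that, for $T$ proper over $R$, every non-empty closed subset of $T$ meets $T_0$.
A scheme of negative dimension is empty. We write $v_\ell$ for the $\ell$-adic
valuation on $\Z$.

\subsection{Regular rings and alterations}\label{regular}

Call a ring \emph{approximable} if it is a filtered colimit of regular
$\Z$-algebras of finite type. Equivalently, every homomorphism to it from a
$\Z$-algebra of finite type factors through a regular $\Z$-algebra of finite
type. This class of rings is stable under filtered colimits and under passing to
smooth algebras.

Popescu \cite{Po19} proved that every regular local ring is a filtered colimit of
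regular local rings essentially of finite type over $\Z$. Since the regular locus
of a $\Z$-algebra of finite type is open, \emph{every regular local ring is
approximable}. By Popescu's desingularization theorem \cite{Po86}, a Noetherian
ring that is geometrically regular over a field or a discrete valuation ring is a
filtered colimit of smooth algebras. Hence it is approximable too. In
particular, our results cover the semilocal rings considered in \cite{PG}.

We use Gabber's theorem on alterations in the following form.

\begin{thm}[{\cite[Theorems 2.1 and 2.4]{IT}}]\label{gabber}
Let $\ell$ be a prime, and let $T$ be an integral separated scheme of finite type
over $\Z[1/\ell]$. There is an integral regular scheme $T'$ with a projective,
surjective, generically finite morphism $T'\to T$ of degree prime to $\ell$.
\end{thm}

\subsection{Local complete intersections and blow-ups}\label{lci}

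Let $R$ be a regular domain with field of fractions $K$. A projective $R$-scheme
$Z$ is \emph{lci of virtual dimension $n$} if, for a closed embedding of $Z$ in a
smooth $R$-scheme of constant relative dimension $c$, the ideal of $Z$ is locally
on $Z$ generated by a regular sequence of length $c-n$. This does not depend on
the embedding \cite[Exp.~VIII]{SGA6}, and it is stable under flat base change.

Such a scheme $Z$ is Cohen--Macaulay, and $Z_K$ is empty or of pure dimension
$n$. A section of a line bundle that vanishes at no generic point of $Z$ is
therefore a non-zero-divisor, and its zero scheme is lci of virtual dimension
$n-1$. Closed embeddings of regular schemes are regular embeddings. Hence an
integral regular scheme that is projective, dominant and generically finite over
$R$ is lci of virtual dimension~$0$.

Now let $P$ be smooth and projective over $R$ of relative dimension $c\geq1$, and
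let $Z\subseteq P$ be lci of virtual dimension $0$, with ideal $\cI$. Let
$\pi:\widetilde P\to P$ be the blow-up of $Z$, with exceptional divisor $E$. If
$g_1,\dots,g_c$ generate $\cI$ locally, a standard chart of $\widetilde P$ is cut
out of $P\times\mathbb A^{c-1}$ by the regular sequence $g_j-w_jg_1$,
$2\leq j\leq c$. Thus $\widetilde P$ and $E$ are lci of virtual dimensions $c$
and $c-1$. The map $E\to Z$ is a $\PP^{c-1}$-bundle, and
\begin{equation}\label{push}
R\pi_*\cO(-E)=\cI,\qquad R\pi_*\cO(jE)=\cO_P\quad\text{for } 0\leq j\leq c-1.
\end{equation}
For $\cO(-E)$ and $\cO$, see \cite[Exp.~VII, Lemme~3.5]{SGA6}. The remaining
cases follow by induction on $j$, because $\cO(-j)$ has no cohomology on
$\PP^{c-1}$ for $1\leq j\leq c-1$.

\subsection{Quadratic spaces over semilocal rings}\label{quadratic}

Let $R$ be a semilocal ring with $1/2\in R$. A \emph{quadratic space} over $R$ is
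a free module of finite rank with a quadratic form $q$ of invertible
determinant. It is \emph{isotropic} if $q(v)=0$ for some unimodular vector $v$,
or equivalently, if it has a hyperbolic plane as an orthogonal summand.

Over a semilocal domain, orthogonal summands can be cancelled. Over a local
ring, the orthogonal group is generated by reflections, and it acts transitively
on unimodular isotropic vectors. For these facts, see \cite{Ba}. We also need
Springer's theorem over semilocal rings, of which a first version is due to Panin
and Rehmann \cite{PR}.

\begin{thm}[\cite{GN}]\label{springer}
Let $B$ be a finite \'etale $R$-algebra of constant odd rank. A quadratic space
over $R$ that is isotropic over $B$ is isotropic over $R$.
\end{thm}

\subsection{Torsors under reductive groups}\label{torsors}

We follow the terminology of \cite{SGA3}. Let $G$ be a reductive group over a
local ring. As in \cite[\S2.2]{Se}, let $S(G)$ be the union of the following
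sets of primes, taken over the irreducible components of the root system of $G$:
\begin{center}
\begin{tabular}{c|c|c|c}
$A_n$ & $B_n$, $C_n$, $G_2$, $D_n$ $(n\geq5)$ & $D_4$, $F_4$, $E_6$, $E_7$ & $E_8$\\
\hline
divisors of $2(n+1)$ & $2$ & $2,3$ & $2,3,5$
\end{tabular}
\end{center}
A component of type $D_4$ is \emph{non-trialitarian} if its stabilizer in the
\'etale fundamental group of the base acts on its Dynkin diagram through a group
of order at most~$2$.

We use three facts about a torsor $\mathcal E$ under a semisimple group $G$ over
a field $F$ of characteristic zero.
\begin{enumerate}
\item[(F1)] If $p\notin S(G)$, then $\mathcal E$ has a point over a finite
extension of degree prime to~$p$.
\item[(F2)] Suppose that $G$ is simply connected or adjoint, has no factor of
type $E_8$, and that each exceptional factor other than $G_2$ (including
trialitarian $D_4$) is quasi-split. If $\mathcal E$ has a zero-cycle of degree
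one, then it is trivial \cite{Bl}.
\item[(F3)] Suppose that all factors of $G$ have type $A$, $B$ or $C$. If
$\mathcal E$ has a zero-cycle of degree one, then it is trivial \cite{Bh}.
\end{enumerate}
Fact (F1) follows from Tits's theorem \cite{Ti} that an absolutely simple group
$H$ splits over an extension whose degree has all prime factors in $S(H)$.
Indeed, pass to the fixed field of a Sylow pro-$p$-subgroup of the absolute
Galois group. Over this field and its finite extensions, all forms of the
absolutely simple factors are split, so $G_\ad$ has trivial $H^1$ by Shapiro's
lemma. The centre of $G$ has order prime to $p$, so its $H^1$ is trivial as well.

Over an unramified regular local ring, a generically trivial torsor under a
reductive group $G$ is trivial. This is \cite[Theorem~1.2]{Ce1} for quasi-split
$G$, and the main theorem of \cite{Liu} in general.

Finally, let $(A,I)$ be a henselian pair. Then finite \'etale algebras and points
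of smooth affine schemes lift from $A/I$ to $A$ \cite{El}, and the two rings have
equivalent categories of finite \'etale algebras. Semisimple groups and torsors
under them lift as well \cite[\S6.1]{Ce2}.

\section{\'Etale multisections from one-surjective pullbacks}

We first fix the class of schemes within which the gluing takes place. Until
Theorem~\ref{index}, $R$ is a regular semilocal domain with infinite residue
fields and field of fractions $K$. Let $X$ be smooth and projective over $R$ of
constant relative dimension, and let $X^\circ\subseteq X$ be an open subscheme
that is dense in every fibre.

A \emph{virtual multisection} of $X$ is a projective $X$-scheme $Z$ that is lci
of virtual dimension $0$ over $R$. Its generic fibre is finite, and we put
\begin{equation}
\deg Z:=\dim_K\cO(Z_K).
\end{equation}
Its closed fibres may have positive dimension, and the map $Z\to X$ need not be
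an embedding. An \emph{\'etale multisection} of $X^\circ$ is a finite \'etale
$R$-scheme with an $R$-morphism to $X^\circ$.

\subsection{Gluing a virtual multisection into a complete intersection}

The first lemma lets us impose conditions on the closed fibres and on the total
space at the same time.

\begin{lem}\label{choice}
Let $T$ be a projective $R$-scheme, let $\cM$ be a line bundle on $T$, and let
$V$ be a finitely generated $R$-module of sections generating $\cM$. Let
$\Xi\subseteq T$ be a finite set of points. Let $W\subseteq T_0$ be a locally
closed subscheme that is smooth over the residue fields, and on which $V$ defines
an immersion into projective space. Then there is $s\in V$ that vanishes at no
point of $\Xi$ and cuts out a smooth divisor, possibly empty, on $W$.
\end{lem}

\begin{proof}
For $\xi\in\Xi$, the sections vanishing at $\xi$ form a proper submodule
$V_\xi\subset V$. By Nakayama's lemma, there is a maximal ideal $\fm$ such that
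the image of $V_\xi$ in $V/\fm V$ is a proper subspace. For each maximal ideal
$\fm$, Bertini's theorem gives a dense open subset of $V/\fm V$ whose members cut
out a smooth divisor on the part of $W$ over $\fm$. Since $R/\fm$ is infinite, we
can choose a member of this subset outside the finitely many subspaces just
described. The Chinese remainder theorem lifts these choices to a single
$s\in V$.
\end{proof}

\begin{lem}\label{link}
Let $Z$ be a non-empty virtual multisection of $X$. There exist a virtual
multisection $Z'$, a closed subscheme $D\subseteq Z'$, and a commutative square
of projective $X$-schemes
\begin{equation}\label{square}
\begin{CD}
D @>>> Z'\\
@V{\pi}VV @VV{\pi}V\\
Z @>>> Y
\end{CD}
\end{equation}
whose horizontal arrows are closed embeddings, with the following properties.
\begin{enumerate}
\item[(i)] We have $D_K=\emptyset$ and $\dim D_0\leq\dim Z_0-1$.
\item[(ii)] The scheme $(Z'\setminus D)_0$ is finite and maps to $X^\circ$, and
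$Z'$ is \'etale over $R$ at each of its points.
\item[(iii)] The map $\pi_*\cO_{Z'}\to\pi_*\cO_D$ is surjective, and $\cO_Y$ is
the pullback
\begin{equation}\label{pullback}
\cO_Y\;\cong\;\cO_Z\underset{\pi_*\cO_D}{\times}\pi_*\cO_{Z'}\,.
\end{equation}
\item[(iv)] There is an \'etale multisection $Y^\flat$ of $X^\circ$ such that
\begin{equation}\label{degrees}
\deg Z+\deg Z'=\deg Y^\flat .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Embed $Z$ as a closed subscheme of $P:=\PP^N_X$ with $N\geq1$. Let $c\geq1$ be
the relative dimension of $P$ over $R$. Let $\Delta\subseteq P$ be the preimage
of $X\setminus X^\circ$, so that $\dim\Delta_0\leq c-1$. We use the notation
$\cI$, $\pi:\widetilde P\to P$ and $E$ of Section~\ref{lci}, and we identify
$\widetilde P\setminus E$ with $P\setminus Z$.

Choose a very ample line bundle $\cL$ on $P$ and an integer $m\geq1$ such that
$\cI\otimes\cL^{m-1}$ is generated by its global sections. Put
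\begin{equation}
V:=H^0(P,\cI\otimes\cL^m),\qquad \cM:=\pi^*\cL^m(-E).
\end{equation}
The elements of $V$ are sections of $\cM$, and they generate it. Moreover, $V$
contains all products of a section of $\cI\otimes\cL^{m-1}$ with a section of
$\cL$. Hence $V$ defines an immersion on $P\setminus Z$.

We choose $s_1,\dots,s_c\in V$ one after another. Let $Z^{(i)}$ be the zero
scheme in $\widetilde P$ of $s_1,\dots,s_i$, viewed as sections of $\cM$, with
$Z^{(0)}=\widetilde P$. Set
\begin{equation}
D^{(i)}:=Z^{(i)}\cap E,\qquad W^{(i)}:=(Z^{(i)}\setminus E)_0\,.
\end{equation}
The scheme $W^{(0)}$ is open in $P_0$, so it is smooth. Using
Lemma~\ref{choice}, take $s_{i+1}$ so that it cuts out a smooth divisor on
$W^{(i)}$ and vanishes at no generic point of any of the four schemes
\begin{equation}\label{four}
Z^{(i)},\qquad D^{(i)},\qquad (D^{(i)})_0,\qquad W^{(i)}\cap\Delta .
\end{equation}
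Define $Z':=Z^{(c)}$ and $D:=D^{(c)}$. Let $Y\subseteq P$ be the zero scheme of
$s_1,\dots,s_c$, now viewed as sections of $\cL^m$, and let $\cJ\subseteq\cI$ be
its ideal. This gives the square~\eqref{square}.

By the conditions on the first two schemes in \eqref{four}, the sections
$s_1,\dots,s_c$ form a regular sequence both on $\widetilde P$ and on $E$. Thus
$Z'$ is lci of virtual dimension $0$, and $D$ is lci of virtual dimension $-1$.
In particular, $Z'$ is a virtual multisection and $D_K=\emptyset$. Regular
sequences in a Noetherian local ring can be permuted, so $D$ is an effective
Cartier divisor on $Z'$.

Since $E\to Z$ is a $\PP^{c-1}$-bundle, we have $\dim E_0=\dim Z_0+c-1$. By the
condition on the third scheme in \eqref{four}, each of the $c$ sections lowers
this dimension. This proves~(i).

Likewise, the condition on the fourth scheme gives $W^{(c)}\cap\Delta=\emptyset$.
The scheme $W^{(c)}=(Z'\setminus D)_0$ is empty or smooth of dimension zero. Near
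any of its points, $Z'$ is cut out of the smooth $R$-scheme $P$, of relative
dimension $c$, by $c$ equations with independent relative differentials. The
Jacobian criterion yields~(ii).

To prove (iii), resolve $\cO_{Z'}$ by the Koszul complex of $s_1,\dots,s_c$ on
$\widetilde P$, and twist by $\cO(-E)$. For $0\leq j\leq c$, the term of degree
$-j$ is a sum of copies of $\pi^*\cL^{-mj}((j-1)E)$. By \eqref{push}, these
sheaves have no higher direct images. Hence $R\pi_*\cO_{Z'}(-E)$ is computed by a
complex in non-positive degrees that ends with
\begin{equation}
(\cL^{-m})^{\oplus c}\xrightarrow{\ (s_1,\dots,s_c)\ }\cI .
\end{equation}
Therefore $R^1\pi_*\cO_{Z'}(-E)=0$, and the natural map
$\cI/\cJ\to\pi_*\cO_{Z'}(-E)$ is an isomorphism. We obtain a commutative diagram
with exact rows
\begin{equation}
\begin{CD}
0 @>>> \cI/\cJ @>>> \cO_Y @>>> \cO_Z @>>> 0\\
@. @| @VVV @VVV\\
0 @>>> \cI/\cJ @>>> \pi_*\cO_{Z'} @>>> \pi_*\cO_D @>>> 0,
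\end{CD}
\end{equation}
which is assertion (iii).

The one-surjective pullback \eqref{pullback} gives the Mayer--Vietoris sequence
\begin{equation}
0\lra\cO_Y\lra\cO_Z\oplus\pi_*\cO_{Z'}\lra\pi_*\cO_D\lra0 .
\end{equation}
As $D_K=\emptyset$, the scheme $Y_K$ is finite of degree $\deg Z+\deg Z'$. It is
cut out of $P_K$ by $c$ sections of $\cL^m$, so B\'ezout's theorem identifies this
degree with the intersection number $m^c(\cL_K^{\,c})$.

Finally, repeat the choice of $c$ sections with the same $P$, $\cL$ and $m$, but
with the empty scheme in place of $Z$. Let $Y^\flat\subseteq P$ be their zero
scheme. The proof of (ii) shows that $Y^\flat$ is \'etale over $R$ and disjoint
from $\Delta$ along its closed fibres. By properness, it is finite \'etale and
maps to $X^\circ$. Its degree is again $m^c(\cL_K^{\,c})$, which proves~(iv).
\end{proof}

\begin{rem}\em
The map $D\to Z$ is in general not an embedding. Write $s_i=\sum_ja_{ij}g_j$ in
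terms of local generators of $\cI$. The fibre of $D$ over $z\in Z$ is the
projectivized kernel of the matrix $(a_{ij}(z))$, and it has positive dimension
where the rank drops by two or more. Replacing $Z'$ by its image in $Y$ would
produce a pullback of two surjections, but would in general destroy the lci
property at such points. We need this property to apply the lemma again.
\end{rem}

\subsection{The index is computed by \'etale multisections}

Iterating Lemma~\ref{link} removes the positive-dimensional part of the closed
fibres.

\begin{prop}\label{moving}
The degree of a virtual multisection of $X$ is an integral linear combination of
degrees of \'etale multisections of $X^\circ$.
\end{prop}

\begin{proof}
We may assume that the virtual multisection $Z$ is non-empty, and we argue by
induction on $e:=\dim Z_0\geq0$. Take $Z'$, $D$ and $Y^\flat$ as in
Lemma~\ref{link}. By \eqref{degrees}, it suffices to treat $Z'$.

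If $e=0$, then $D_0$ is empty by (i). By (ii), $Z'$ is \'etale over $R$ and maps
to $X^\circ$ along its closed fibres. Being proper, it is an \'etale
multisection. If $e\geq1$, then $Z'_0$ is the union of $D_0$ and a finite set.
Hence $\dim Z'_0\leq e-1$, and the induction hypothesis applies.
\end{proof}

Unwinding the induction gives \'etale multisections
$Y^\flat_0,\dots,Y^\flat_e$ and $Z^\flat$, possibly empty, with
\begin{equation}
\deg Z=\sum_{i=0}^{e}(-1)^i\deg Y^\flat_i+(-1)^{e+1}\deg Z^\flat .
\end{equation}
It remains to produce a virtual multisection from a point of the generic fibre.
We now drop the standing assumptions of this section.

\begin{thm}\label{index}
Let $R$ be a regular local ring or, more generally, an approximable regular
semilocal domain. Let $K$ be its field of fractions, and let $\ell$ be a prime
invertible in $R$. Let $X$ be a smooth projective $R$-scheme, and let
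$X^\circ\subseteq X$ be an open subscheme that is dense in every fibre. Suppose
that $X$ has a point over a field extension of $K$ of degree $n$. Then there is a
finite \'etale $R$-algebra $B$ of rank $b\geq1$ such that
\begin{equation}
X^\circ(B)\neq\emptyset\qquad\text{and}\qquad v_\ell(b)\leq v_\ell(n).
\end{equation}
\end{thm}

\begin{proof}
We first reduce to rings essentially of finite type. The given point spreads out
to a point of $X$ with values in an $R[1/f]$-algebra that is free of rank $n$,
for some non-zero $f\in R$. Since $R$ is approximable, this algebra and its
point descend, together with $f$, $X$, $X^\circ$ and their stated properties, to
a regular $\Z[1/\ell]$-algebra $R_1$ of finite type mapping to $R$
\cite[\S\S8, 9, 17]{EGA}. As $R$ is a domain, we may take $R_1$ to be a domain.
The element $f$ is non-zero in $R_1$.

Over the field of fractions of $R_1$, we get a point with values in an algebra of
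dimension $n$. This dimension is an integral linear combination of the degrees of
the residue fields of the algebra, so one of these degrees has $\ell$-adic
valuation at most $v_\ell(n)$. The conclusion of the theorem is stable under base
change. We may therefore replace $R$ by the semilocalization of $R_1$ at the
preimages of the maximal ideals of $R$. We then have a closed point $x\in X_K$
with $v_\ell([\kappa(x):K])\leq v_\ell(n)$. Replacing $X$ by its connected
component containing $x$, we may also assume that its relative dimension is
constant.

Let $T$ be the reduced closure of $x$ in the model of $X$ over $R_1$, and let
$T'\to T$ be given by Theorem~\ref{gabber}. The scheme $Z:=T'\times_{R_1}R$ is
integral, regular and projective over $X$, and it is dominant and generically
finite over $R$. By Section~\ref{lci}, it is lci of virtual dimension $0$. Its
degree satisfies $v_\ell(\deg Z)\leq v_\ell(n)$.

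Let $R(t)$ be the localization of $R[t]$ at the polynomials whose coefficients
generate the unit ideal. This is a regular semilocal domain, flat over $R$, with
infinite residue fields. Apply Proposition~\ref{moving} to $Z_{R(t)}$. At least
one of the resulting \'etale multisections has a degree $b_1\geq1$ with
$v_\ell(b_1)\leq v_\ell(n)$. It is already defined over $R[t][1/g]$, for some
polynomial $g$ whose coefficients generate the unit ideal.

To specialize $t$, choose an integer $b_2>\deg g$ prime to $\ell$. For each
maximal ideal $\fm$ of $R$, there is a monic separable polynomial of degree $b_2$
over $R/\fm$ that is coprime to the reduction of $g$. Indeed, take an irreducible
polynomial if $R/\fm$ is finite, and a product of suitable distinct linear
factors otherwise. Lift these polynomials to a single monic $h\in R[t]$. Then
$R[t]/(h)$ is finite \'etale over $R$ of rank $b_2$, and $g$ is invertible in it.
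Pulling our multisection back to $R[t]/(h)$ gives the required algebra $B$, of
rank $b_1b_2$.
\end{proof}

\section{Quadratic spaces over regular local rings}

A quadratic space of rank $r\geq2$ over a semilocal ring $R$ containing $1/2$
defines a smooth quadric $Q\subseteq\PP^{r-1}_R$. Line bundles over semilocal
rings are trivial. Hence, for a semilocal $R$-algebra $B$, we have
$Q(B)\neq\emptyset$ if and only if the space is isotropic over $B$.

\subsection{Rationally isotropic spaces are isotropic}

\begin{thm}\label{ct}
Let $R$ be a regular local ring or, more generally, an approximable regular
semilocal domain. Assume that $1/2\in R$, and let $K$ be the field of fractions
of $R$. If a quadratic space over $R$ is isotropic over $K$, then it is isotropic
over $R$.
\end{thm}

\begin{proof}
The rank is at least two, and the associated quadric has a $K$-point. Apply
Theorem~\ref{index} with $X=X^\circ=Q$, $n=1$ and $\ell=2$. It shows that the
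space is isotropic over a finite \'etale $R$-algebra of odd rank. Now apply
Theorem~\ref{springer}.
\end{proof}

\subsection{Witt groups and orthogonal groups}

The following consequences of Theorem~\ref{ct} are obtained by the usual
arguments (cf.~\cite{CT,Pa09}). For ramified local rings, the injectivity of the
map on Witt groups was known in dimension at most four \cite{BW}.

\begin{cor}\label{witt}
Let $R$ and $K$ be as in Theorem~\ref{ct}, and let $q$ and $q'$ be quadratic
spaces over $R$.
\begin{enumerate}
\item[(i)] The space $q$ is the orthogonal sum of a hyperbolic space and a space
that is anisotropic over $K$. In particular, $W(R)\to W(K)$ is injective.
\item[(ii)] If $q'_K$ is an orthogonal summand of $q_K$, then $q'$ is an
orthogonal summand of $q$. In particular, a unit of $R$ represented by $q$ over
$K$ is represented by $q$ over $R$.
\item[(iii)] The maps $H^1(R,\mathrm O(q))\to H^1(K,\mathrm O(q))$ and
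$H^1(R,\mathrm{SO}(q))\to H^1(K,\mathrm{SO}(q))$ of \'etale cohomology sets are
injective.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), use Theorem~\ref{ct} to split off hyperbolic planes for as long as the
complement is isotropic over $K$.

For (ii), let $r$ be the rank of $q'$. The space $q\perp(-q')$ has $r$ hyperbolic
planes as a summand over $K$, and hence over $R$ by (i). The sum of $r$
hyperbolic planes is isometric to $q'\perp(-q')$. Cancelling $-q'$ proves the
claim.

Torsors under $\mathrm O(q)$ correspond to quadratic spaces of the same rank as
$q$, so (ii) gives the first half of (iii). Reflections show that the determinant
maps the orthogonal group of any non-zero quadratic space onto
$\mu_2(R)=\{\pm1\}$. Hence $H^1(R,\mathrm{SO}(q))\to H^1(R,\mathrm O(q))$ is
injective, and the second half follows.
\end{proof}

For example, if $-1$ is a sum of $r$ squares in $K$, then it is a sum of $r$
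squares in $R$.

\subsection{Pullbacks of local rings}

One-surjective pullbacks can also be formed in the base, and this takes us
beyond regular rings.

\begin{lem}\label{glue}
Let $R=R_1\times_{R_{12}}R_2$, where $R_1$, $R_2$ and $R_{12}$ are local rings
containing $1/2$ and $R_1\to R_{12}$ is surjective. A quadratic space over $R$
that is isotropic over $R_1$ and over $R_2$ is isotropic over $R$.
\end{lem}

\begin{proof}
Let $v_i$ be a unimodular isotropic vector over $R_i$. Over $R_{12}$, a product
of reflections carries the image of $v_1$ to the image of $v_2$. A vector of
invertible length over $R_{12}$ lifts to a vector of invertible length over
$R_1$, so this product lifts to an isometry $g$ over $R_1$. Then $(gv_1,v_2)$ is
an isotropic vector over $R$. It is unimodular, because an element of $R$ whose
image in $R_2$ is a unit is itself a unit.
\end{proof}

\begin{cor}
Let $R$ be a reduced Noetherian local ring containing $1/2$ whose irreducible
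components are regular. A quadratic space over $R$ that is isotropic at every
generic point of $\Spec R$ is isotropic.
\end{cor}

\begin{proof}
Let $\fp_1,\dots,\fp_r$ be the minimal primes, and put
$I_j:=\fp_1\cap\dots\cap\fp_j$. By Theorem~\ref{ct}, the space is isotropic over
each $R/\fp_j$. The ring $R/I_j$ is the pullback of $R/\fp_j$ and $R/I_{j-1}$
over $R/(\fp_j+I_{j-1})$. Apply Lemma~\ref{glue} inductively.
\end{proof}

\section{Generically trivial torsors over ramified rings}

A ramified regular local ring essentially of finite type over $\Z$ is a quotient
of an unramified one. After henselization, torsors lift along this quotient map.
The difficulty is that there is no evident way to lift a generic trivialization.
Trivializations over finite \'etale algebras do lift, and Theorem~\ref{index}
supplies them.

\subsection{Quasi-split groups}

\begin{lem}\label{lift}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$, essentially of
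finite type over $\Z$. Let $G$ be a semisimple $R$-group with $p\notin S(G)$, and
let $\mathcal E$ be a $G$-torsor. Suppose that, for each prime $\ell\neq p$, the
torsor $\mathcal E$ has a point over a finite \'etale $R$-algebra of rank prime
to $\ell$.

Then there is a henselian pair $(A,I)$, with $A$ an unramified regular local ring
and $A/I=R$, and there are lifts $\widetilde G$ and $\widetilde{\mathcal E}$ to
$A$, such that the generic fibre of $\widetilde{\mathcal E}$ has a zero-cycle of
degree one.
\end{lem}

\begin{proof}
Write $R$ as a quotient of a local ring of $\Z[y_1,\dots,y_N]$, and let $(A,I)$
be the henselization of this local ring along the kernel. Then $A$ is a
Noetherian local ring with the same completion, so it is regular and unramified.
Its field of fractions $F$ has characteristic zero. Choose lifts $\widetilde G$
and $\widetilde{\mathcal E}$ as in Section~\ref{torsors}.

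Fix $\ell\neq p$. Let $B$ be finite \'etale over $R$, of rank prime to $\ell$,
with $\mathcal E(B)\neq\emptyset$, and lift it to a finite \'etale $A$-algebra
$\widetilde B$. The pair $(\widetilde B,I\widetilde B)$ is henselian, and
$\widetilde{\mathcal E}$ is smooth and affine. Hence
$\widetilde{\mathcal E}(\widetilde B)\neq\emptyset$. One of the field factors of
$\widetilde B\otimes_AF$ has degree prime to $\ell$, so
$\widetilde{\mathcal E}_F$ has a closed point of degree prime to $\ell$. By (F1),
it also has a closed point of degree prime to $p$. Thus the degrees of its closed
points have greatest common divisor one.
\end{proof}

\begin{thm}\label{qs}
Let $R$ be a regular local ring with field of fractions $K$. Let $G$ be a
reductive $R$-group without factors of type $E_8$, and assume that the residue
characteristic of $R$ is not in $S(G)$.
\begin{enumerate}
\item[(i)] If $G_K$ has a Borel subgroup, then so does $G$.
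\item[(ii)] If $G$ is quasi-split, then every generically trivial $G$-torsor is
trivial.
\end{enumerate}
\end{thm}

\begin{proof}
For rings containing a field, see \cite[Theorem~9.5]{Ce1} and \cite{FP,Pa20}. Let
$R$ have mixed characteristic $(0,p)$. By Popescu's theorem from
Section~\ref{regular}, we may assume that $R$ is essentially of finite type over
$\Z$.

To prove (i), let $H$ be the quasi-split inner form of $G_\ad$, with a Borel
subgroup $B_H$ and a maximal torus $T_H\subseteq B_H$. Then $G_\ad$ is the twist
of $H$ by an $H$-torsor $\mathcal E$, and the scheme of Borel subgroups of $G$ is
the smooth projective scheme $X=\mathcal E/B_H$. Since $H$ is adjoint and
quasi-split, $T_H$ is the Weil restriction of $\mathbb G_m$ from a finite \'etale
algebra \cite[Exp.~XXIV, \S3]{SGA3}. Hence $B_H$-torsors over semilocal rings are
trivial. It follows that $\mathcal E$ is trivial over every semilocal $R$-algebra
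over which $X$ has a point.

By hypothesis, $X(K)\neq\emptyset$. Theorem~\ref{index} therefore verifies the
assumption of Lemma~\ref{lift} for $H$ and $\mathcal E$. The resulting group
$\widetilde H$ is quasi-split, because the scheme of pairs consisting of a Borel
subgroup and a maximal torus in it is smooth and affine. By (F2), the torsor
$\widetilde{\mathcal E}$ is generically trivial. As $A$ is unramified,
$\widetilde{\mathcal E}$ is trivial by \cite[Theorem~1.2]{Ce1}. Restricting to
$R$, we find that $\mathcal E$ is trivial, so $X(R)\neq\emptyset$.

To prove (ii), let $T_G\subseteq B_G\subseteq G$ be a maximal torus and a Borel
subgroup, and let $\mathcal E$ now be a generically trivial $G$-torsor. Part (i),
applied to the twist of $G$ by $\mathcal E$, shows that $\mathcal E/B_G$ has an
$R$-point. Since $H^1(R,B_G)=H^1(R,T_G)$, the torsor $\mathcal E$ is induced from
a $T_G$-torsor. The group $G(K)$ acts transitively on $(G/B_G)(K)$, so
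$H^1(K,T_G)\to H^1(K,G)$ has trivial kernel. Thus this $T_G$-torsor is
generically trivial. Generically trivial torsors under tori over regular local
rings are trivial \cite[Theorem~4.1]{CTS}, which completes the proof.
\end{proof}

\subsection{Semisimple groups of classical type}

In the absence of a Borel subgroup, we apply Theorem~\ref{index} to a
compactification of the torsor itself. The next lemma is a variant of the usual
construction of toroidal compactifications.

\begin{lem}\label{compact}
Let $R$ be a regular local ring, and let $G$ be a semisimple $R$-group whose
centre $\mu$ has order invertible in $R$. Every $G$-torsor $\mathcal E$ is an
open subscheme, dense in every fibre, of a smooth projective $R$-scheme.
\end{lem}

\begin{proof}
The wonderful compactification of $G_\ad$ is a smooth projective $R$-scheme with
an action of $G_\ad\times G_\ad$, in which the complement of $G_\ad$ is a
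relative normal crossings divisor \cite{Li}. Its anticanonical bundle is ample
and equivariant. Twisting by $\mathcal E/\mu$ therefore gives a smooth projective
compactification $M$ of $\mathcal E/\mu$ with a boundary of the same kind.

Let $M'$ be the normalization of $M$ in the finite \'etale cover
$\mathcal E\to\mathcal E/\mu$. It is finite over $M$. Over a strict
henselization of $M$, Kummer theory shows that this $\mu$-torsor is obtained by
extracting roots of monomials in the local equations of the boundary. Hence $M'$
is \'etale locally a normal toric scheme over $R$, with $\mathcal E$
corresponding to the open torus. In particular, $M'$ with its boundary is
logarithmically regular.

By \cite[Theorem~5.10]{Ni}, there is a logarithmic blow-up $X\to M'$ with $X$
regular. This morphism is projective, is an isomorphism over $\mathcal E$, and is
\'etale locally given by a subdivision of cones. Thus $X$ is \'etale locally a
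regular toric scheme over $R$. Such a scheme is smooth over $R$, and its open
torus is dense in every fibre.
\end{proof}

\begin{thm}\label{classical}
Let $R$ be a regular local ring, and let $G$ be a semisimple $R$-group such that
the residue characteristic of $R$ is not in $S(G)$. Assume one of the following:
\begin{enumerate}
\item[(a)] all factors of $G$ have type $A$, $B$ or $C$;
\item[(b)] $G$ is simply connected or adjoint, all its factors have type $A$,
$B$, $C$, $D$ or $G_2$, and those of type $D_4$ are non-trialitarian.
\end{enumerate}
Then every generically trivial $G$-torsor is trivial.
\end{thm}

\begin{proof}
As before, we may assume that $R$ has mixed characteristic $(0,p)$ and is
essentially of finite type over $\Z$. Let $\mathcal E$ be a generically trivial
torsor. Since $p\notin S(G)$, the centre of $G$ has order prime to $p$, and
Lemma~\ref{compact} gives a smooth projective compactification $X$ of
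$\mathcal E$. Theorem~\ref{index}, with $X^\circ=\mathcal E$ and $n=1$, verifies
the assumption of Lemma~\ref{lift}.

The lifted group $\widetilde G$ has the same root datum as $G$. The rings $A$ and
$R$ have equivalent categories of finite \'etale algebras, so the factors of type
$D_4$ remain non-trialitarian. By (F3) in case (a), and by (F2) in case (b), the
torsor $\widetilde{\mathcal E}$ is generically trivial. Since $A$ is unramified,
it is trivial by \cite{Liu}. Hence so is its restriction $\mathcal E$ to $R$.
\end{proof}

The restrictions on the type of $G$ in Theorem~\ref{classical} enter only through
(F2) and (F3). These are cases of Serre's question \cite[\S2.4]{Se} whether a
torsor with a zero-cycle of degree one is trivial. A positive answer for a given
root datum over fields of characteristic zero would extend the theorem to that
root datum by the same proof. The restriction on the residue characteristic has a
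different source. Proposition~\ref{moving} holds integrally, but
Theorem~\ref{gabber} does not control the $p$-part of the degree. We leave these
remaining cases of the Grothendieck--Serre conjecture open.

\end{document}
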